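# Growth of arbitrary sets under linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a finitely supported probability measure on $GL(n,\mathbb F)$, where $\mathbb F$ is any field, and let $\alpha$ be the largest mass it gives to a coset of a virtually soluble subgroup. We prove that convolution by $\mu$ has norm at most $C\alpha^c$ on $\ell^2$, where $C,c>0$ depend only on $n$. This solves the 1% problem of Becker and Breuillard, with a polynomial bound. It follows that if $|SX|\le K|X|$ for a single finite set $X$, however large, then a proportion at least $(2K)^{-O_n(1)}$ of $S$ lies in one such coset.

We also bound the norm on homogeneous spaces of simple algebraic groups, and deduce a polynomial bound for the eigenvalues of Cayley graphs of $SL(n,p)$ for almost all primes $p$.

## 1. Introduction

Let a group $\Gamma$ act on a set $\Omega$ and let $\mu$ be a finitely supported probability measure on $\Gamma$. Averaging translates with respect to $\mu$ defines an operator on $\ell^2(\Omega)$. We write $\|\mu\|_\Omega$ for its norm, and simply $\|\mu\|$ when $\Omega=\Gamma$. If $\mu$ is uniform on a set $S$, then Cauchy–Schwarz gives
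$$|SX|\ge\|\mu\|_\Omega^{-2}\,|X|\qquad\text{for every finite }X\subseteq\Omega. \tag{1}$$
So a bound on the norm is a growth theorem for all sets $X$ at once.

Following Helfgott [He], Pyber and Szabó [PS] and independently Breuillard, Green and Tao [BGT] proved the product theorem.

**Theorem 1.** *If $S$ generates a finite simple group $L$ of Lie type of rank $r$, then $S^3=L$ or $|S^3|\ge|S|^{1+\varepsilon}$, with $\varepsilon=\varepsilon(r)>0$.*

Pyber and Szabó also showed that, over any field, a symmetric set $S\subseteq GL(n,\mathbb F)$ with $|S^3|\le K|S|$ is covered by $K^{O_n(1)}$ cosets of a virtually soluble subgroup [PS, Theorem 10]. The structure of such sets was determined further in [EMPS]. These results gain a power of $|S|$, but they say nothing about $|SX|$ when $X$ is much larger than every fixed power of $|S|$.

A second line of work allows every $X$ but gains only a constant. Breuillard's strong Tits alternative [Br2] bounds $\|\mu\|$ away from $1$ in terms of $n$ and $|S|$, for $\mu$ uniform on a symmetric set $S$ generating a non-amenable group. Becker and Breuillard [BB1] proved a uniform spectral gap for semisimple groups, valid for every measure that is not almost entirely supported on a coset of a proper algebraic subgroup. They asked for the following statement, and remarked that it seems difficult even in a fixed free group.

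**Problem 2 (the 1% problem).** *Suppose that $\mu$ is a probability measure on $GL(n,\mathbb F)$ with $\|\mu\|\ge\varepsilon$. Must some coset of an amenable subgroup have mass at least $\delta(n,\varepsilon)>0$?*

We prove a theorem that has both the polynomial gain and the uniformity in $X$. Put
$$\alpha(\mu)=\max\{\mu(gH): g\in GL(n,\mathbb F),\ H\le GL(n,\mathbb F)\text{ virtually soluble}\}.$$

**Theorem 3.** *For each $n$ there are $C,c>0$ such that, for every field $\mathbb F$ and every finitely supported probability measure $\mu$ on $GL(n,\mathbb F)$,*
$$\alpha(\mu)\le\|\mu\|\le C\alpha(\mu)^c .$$

The first inequality is classical: a probability measure on an amenable group has norm $1$. The second extends to countably supported measures by truncation, so Problem 2 has a positive answer with $\delta$ polynomial in $\varepsilon$. By (1) we obtain the following.

**Corollary 4.** *Let $S,X\subseteq GL(n,\mathbb F)$ be finite and nonempty. If no coset of a virtually soluble subgroup contains more than $m$ elements of $S$, then*
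$$|SX|\ge C^{-2}\,(|S|/m)^{2c}\,|X| .$$

For $X=S$ this gives the covering statement above, because a set with $m$ elements in a coset of $H$ is covered by $|S^2|/m$ cosets of a conjugate of $H$. Earlier polynomial results of this kind in free and hyperbolic groups, such as [Ra] and [DS], concern the powers of $S$.

For a measure $\mu$ on a connected algebraic group $G$, let $\beta(\mu)$ be the largest mass of a coset of a proper closed subgroup of $G$.

**Theorem 5.** *Let $G$ be a connected almost simple algebraic group over an algebraically closed field of characteristic $0$. For every proper closed subgroup $H$ and every finitely supported probability measure $\mu$ on $G$,*
$$\|\mu\|_{G/H}\le C\beta(\mu)^c,$$
*where $C,c>0$ depend only on $\dim G$.*

By the Bourgain–Gamburd method [BG] and Theorem 1, the reductions modulo $p$ of a Zariski dense subgroup of $SL(n,\m\mathbb Z)$ give expanders, with a gap that depends on the generators. Becker and Breuillard [BB2] obtained a uniform gap for almost all $p$. Theorem 5 determines the size of the eigenvalues up to the exponent.

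**Theorem 6.** *For each $n\ge2$ there are $C,c>0$ with the following property. Let $\mu$ be a symmetric finitely supported probability measure on $SL(n,\mathbb Z)$, and compute $\beta(\mu)$ in $SL(n,\mathbb C)$. Then for all but $O_\mu(\sqrt x)$ primes $p\le x$, all eigenvalues of $\mu$ on the functions of mean zero on $SL(n,p)$ have absolute value at most $C\beta(\mu)^c$.*

We do not settle the two best known problems in this area. Our constants depend on $n$, so we say nothing about Babai's conjecture in unbounded rank. Theorem 6 omits a sparse set of primes, so it does not give uniform expansion for all $p$. Also, finite groups are virtually soluble, so in positive characteristic Theorem 3 complements Theorem 1 and does not reprove it.

### 1.1. Methods

Heights, the height gap theorem [Br1] and ping-pong with overlapping sets are the tools of [Br2] and [BB1], and we take them from there. Those papers choose one good place of a global field and play ping-pong with a few well chosen words. This yields a constant gain. For a polynomial gain we need an argument that applies to most words and uses all places together.

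We outline it for $SL(n,\mathbb Q)$. The group acts on a space of adelic norms. Call a set of matrices a *cluster of radius $h$* if its elements all carry one norm to within distance $h$ of another. The proof has three steps.

1. Suppose $\sigma,\tau$ are spread out measures on clusters of radius $h$, and $w$ is much longer than $h$. Then $\tau*w*\sigma$ has very small norm (Section 4).
2. If a product of boundedly many random elements has a reasonable chance of being short, then one of the factors has a reasonable chance of lying in a cluster of much smaller radius (Section 5).
3. A measure may live on arbitrarily many scales, so no single $h$ suits it. We split $\mu$ into halves $\mu_0,\mu_1$, where $\mu_0$ is made of the tightest clusters. By steps 1 and 2, one of the terms in a bounded convolution power of $\mu_0+\mu_1$ is negligible. Hence either $\|\mu\|$ is already small, or one half has norm larger than $\|\mu\|$ by a fixed factor. We can halve logarithmically many times, and this gives the power saving (Section 6).

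## 2. Notation

All measures are nonnegative and finitely supported. We put $\check\mu(g)=\mu(g^{-1})$ and $(T_\mu f)(z)=\sum_g\mu(g)f(g^{-1}z)$, and we identify a group element with its point mass. The letters $C,c$ denote positive constants that may change from line to line.

**Fact 7.**

(a) $T_{\mu*\nu}=T_\mu T_\nu$ and $T_{\check\mu}=T_\mu^*$. Hence an alternating product $\mu*\check\mu*\dots*\check\mu$ of $2k$ factors has norm $\|\mu\|_\Omega^{2k}$.

(b) Translating $\mu$ does not change its norm, and $\|\mu\|$ can be computed in any subgroup containing the support.

(c) If there is an equivariant map $\Omega\to\Omega'$, then $\|\mu\|_\Omega\le\|\mu\|_{\Omega'}$.

For (c), replace a function on $\Omega$ by the function on $\Omega'$ which records its $\ell^2$ norm on each fibre, and apply Cauchy–Schwarz on the fibres.

## 3. Norms and heights

A *field with heights* is a field $K$ with absolute values $|\cdot|_v$ and weights $\omega_v>0$ subject to the following conditions.

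- Each absolute value is discrete or comes from an embedding in $\mathbb C$.
- Each $x\ne0$ has $|x|_v=1$ for almost all $v$, and $\sum_v\omega_v\log|x|_v=0$.
- The archimedean weights have sum at most $1$.

We use two examples. The first is a number field, with $\omega_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The second is an infinite finitely generated field of positive characteristic. There $v$ runs over the prime divisors of a normal projective model, $|x|_v=e^{-\mathrm{ord}_vx}$, and $\omega_v=M\deg v$ for an arbitrary $M>0$. In this case the elements with $|x|_v\le1$ for all $v$ form a finite field.

Fix $n\ge2$ and a field with heights $K$. Put $\kappa_v=\log n$ if $v$ is archimedean and $\kappa_v=0$ otherwise. We consider Euclidean or Hermitian norms on $K_v^n$ in the first case and ultrametric norms in the second. A basis $(e_i)$ is orthogonal for an ultrametric norm $a$ if $a(\sum x_ie_i)=\max|x_i|_v\,a(e_i)$.

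Let $\mathcal X_v$ be the set of norms of *volume one*, meaning that $\prod a(e_i)=|\det(e_1,\dots,e_n)|_v$ for an orthogonal basis. The group $SL(n,K_v)$ acts on it by $(ga)(x)=a(g^{-1}x)$.

Any $a,b\in\mathcal X_v$ have a common orthogonal basis. The numbers $\lambda_i=\log(b(e_i)/a(e_i))$ have sum zero, and we put $d_v(a,b)=(\sum\lambda_i^2)^{1/2}$.

**Fact 8.**

(a) The function $d_v$ is an invariant CAT(0) metric. In particular $a,b$ have a midpoint $m$, and for all $z\in\mathcal X_v$
$$d_v(m,z)\le\frac{d_v(a,z)+d_v(b,z)}2,\qquad d_v(m,z)^2\le\frac{d_v(a,z)^2+d_v(b,z)^2}2-\frac{d_v(a,b)^2}4 .$$

(b) We have $|\log(b(x)/a(x))|\le d_v(a,b)$ for all $x\ne0$, and $\log(b(x)/a(x))\ge d_v(a,b)/n$ for some $x$.

(c) Let $u_1,\dots,u_{n^2}\in M_n(K_v)$, and let $\|u_i\|$ be the operator norm from $a$ to $b$. The determinant of these $n^2$ vectors in the standard basis of $M_n$ satisfies
$$|\det(u_1,\dots,u_{n^2})|_v\le\prod_i e^{\kappa_v}\|u_i\| .$$

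For (a) see [BH, Chapter II.10], [GI] and [Pa]. Part (b) follows from $\sum\lambda_i=0$. Part (c) is Hadamard's inequality in orthogonal bases, where the volumes cancel.

An *adelic norm* is a family $a=(a_v)$ with $a_v\in\mathcal X_v$ equal to the standard norm for almost all $v$. Midpoints are taken place by place. For adelic norms $a,b$ and a point $z=[x]$ of $\mathbb P=\mathbb P^{n-1}(K)$ we put
$$d(a,b)=\sum_v\omega_vd_v(a_v,b_v),\qquad \mathrm{ht}_a(z)=\sum_v\omega_v\log a_v(x).$$
Then $|\mathrm{ht}_a-\mathrm{ht}_b|\le d(a,b)$, and $\mathrm{ht}_{ga}(gz)=\mathrm{ht}_a(z)$ for $g\in SL(n,K)$.

**Definition 9.** The *radius* of a finite set $B\subseteq SL(n,K)$ is
$$\mathrm{rad}(B)=\inf_{a,a'}\ \max_{g\in B}\ d(ga,a').$$
Fix $\eta>0$. We call $B$ *degenerate* if $\mathrm{rad}(B)<\eta$, or if $B$ or $B^{-1}$ does not span $M_n(K)$. The largest $\mu$-mass of a degenerate set is denoted by $\theta(\mu)$.

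Note that $\mathrm{rad}(B^{-1})=\mathrm{rad}(B)$ and $\theta(\check\mu)=\theta(\mu)$.

## 4. A long element between two clusters

Put $t=n^3+n^2+n$. We say that a set of matrices is in *general position* if each of its subsets of size at most $n^2$ is linearly independent.

**Lemma 10.** *There is $A=A(n)$ with the following property. Let $g_1,\dots,g_t\in SL(n,K)$ be in general position, and let $a,a',b$ be adelic norms such that*
$$d(g_ia,a')\le h\ \text{ for all }i,\qquad d(a',b)\ge A(h+1).$$
*Then for every $z\in\mathbb P$ there is an $i$ with $\mathrm{ht}_b(g_iz)>\mathrm{ht}_{a'}(g_iz)$.*

*Proof.* Put $h_v=\max_id_v((g_ia)_v,a'_v)$ and $D_v=d_v(a'_v,b_v)$. Then $\sum\omega_vh_v\le th$. Operator norms are taken from $a_v$ to $a'_v$, so $\|g_i\|\le e^{h_v}$.

For a set $I$ of $n^2$ indices let $\Delta_I\in K^*$ be the determinant of $(g_i)_{i\in I}$, and put
$$e_{I,v}=n^2(h_v+\kappa_v)-\log|\Delta_I|_v,\qquad e_v=\sum_Ie_{I,v}.$$
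By Fact 8(c) each $e_{I,v}$ is nonnegative. By the product formula,
$$\sum_v\omega_ve_v\le2^tn^2(th+\log n). \tag{2}$$

Let $z=[x]$ and fix $v$. Choose a linear form $\xi\ne0$ with $|\xi(x)|_v=\|\xi\|\,a_v(x)$, and a vector $x'\ne 0$ with $b_v(x')\ge e^{D_v/n}a'_v(x')$. The map $u(y)=\xi(y)x'$ then satisfies
$$b_v(ux)\ge e^{D_v/n}\,\|u\|\,a_v(x).$$
For any $I$ we can write $u=\sum_{i\in I}c_ig_i$. Cramer's rule and Fact 8(c) give $|c_i|_v\le e^{e_v}\|u\|$. Hence some $i\in I$ satisfies
$$\log b_v(g_ix)-\log a_v(x)\ge D_v/n-e_v-2\kappa_v .$$
Since $I$ was arbitrary, this inequality fails for fewer than $n^2$ indices $i$. For those indices the left side is still at least $-D_v-h_v$, by Fact 8(b). As $(t-n^2)/n-n^2=1$, we obtain
$$\sum_{i=1}^t\big(\log b_v(g_ix)-\log a_v(x)\big)\ge D_v-t(e_v+2\kappa_v+h_v).$$

Sum over $v$ with weights $\omega_v$, and use (2) and $\mathrm{ht}_{a'}(g_iz)\le\mathrm{ht}_a(z)+h$. This gives
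$$\sum_{i=1}^t\big(\mathrm{ht}_b(g_iz)-\mathrm{ht}_{a'}(g_iz)\big)\ge d(a',b)-A'(h+1)$$
with $A'=A'(n)$. We may take $A=A'+1$. ∎

**Lemma 11.** *Let $\sigma,\tau$ be probability measures on $SL(n,K)$ with $\theta(\sigma),\theta(\tau)\le\delta$. Suppose that $d(ga,a')\le h$ on the support of $\sigma$ and $d(gb',b)\le h$ on the support of $\tau$. If $w\in SL(n,K)$ satisfies $d(wa',b')\ge A(h+1)$, then*
$$\|\tau*w*\sigma\|_{\mathbb P}\le2\sqrt{2^t\delta}.$$

*Proof.* Consider the subsets
$$E=\{z:\mathrm{ht}_{w^{-1}b'}(z)\le\mathrm{ht}_{a'}(z)\},\qquad E'=\{z:\mathrm{ht}_{wa'}(z)\le\mathrm{ht}_{b'}(z)\}$$
of $\mathbb P$. If $z\notin E$ then $wz\in E'$.

Fix $z\in\mathbb P$, and let $B$ consist of those $g$ in the support of $\sigma$ for which $gz\in E$. By Lemma 10, a maximal subset $B_0\subseteq B$ in general position has fewer than $t$ elements. Each element of $B$ lies in the span of fewer than $n^2$ elements of $B_0$. So $B$ is covered by $2^t$ proper subspaces, and $\sigma(B)\le2^t\delta$. By convexity,
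$$\|1_ET_\sigma f\|^2\le\sum_z|f(z)|^2\,\sigma\{g:gz\in E\}\le2^t\delta\,\|f\|^2 .$$

The same argument applies to $\check\tau$, with $b,b',wa'$ in place of $a,a',w^{-1}b'$. It shows that $T_\tau1_{E'}=(1_{E'}T_{\check\tau})^*$ has norm at most $\sqrt{2^t\delta}$. The lemma follows from the identity
$$T_\tau T_wT_\sigma=T_\tau T_w(1_ET_\sigma)+(T_\tau1_{E'})T_w1_{\mathbb P\setminus E}T_\sigma .\qquad∎$$

## 5. Short products force small clusters

The next lemma says that a martingale in a CAT(0) space cannot stay near a point. We need it for the first moment, since the result will be summed over the places.

**Lemma 12.** *Let $z_0,\dots,z_\ell$ be random points of $\mathcal X_v$. Suppose that, given $z_0,\dots,z_{j-1}$, the point $z_j$ is chosen uniformly from two points with midpoint $z_{j-1}$ and at a fixed distance $d_j$ from each other. Suppose also that $z_0$ is not random. Then for every $b\in\mathcal X_v$,*
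$$\mathbb E\,d_v(z_\ell,b)\ge\tfrac16\Big(\sum_jd_j^2\Big)^{1/2}.$$

*Proof.* Put $s^2=\sum d_j^2$ and $u_j=d_v(z_j,b)$. By Fact 8(a), both $u_j$ and $u_j^2-\frac14\sum_{i\le j}d_i^2$ are submartingales. Moreover $|u_j-u_{j-1}|\le s/2$.

We may assume that $u_0<s/2$, since $\mathbb Eu_\ell\ge u_0$. Let $J$ be the first index with $u_J\ge s/2$, or $\ell$ if there is none. Then $u_J\le s$. If $q$ is the probability that $u_J\ge s/2$, we have
$$\mathbb Eu_J\ge qs/2,\qquad s\,\mathbb Eu_J\ge\mathbb Eu_J^2\ge(1-q)s^2/4 .$$
Therefore $\mathbb Eu_\ell\ge\mathbb Eu_J\ge s/6$. ∎

**Lemma 13.** *Let $g_1,\dots,g_\ell$ be independent random elements of $SL(n,K)$ with laws $\nu_1,\dots,\nu_\ell$, and let $a,b$ be adelic norms. Suppose that $d(g_1\cdots g_\ell a,b)\le R$ with probability $p>0$. Then there are an index $j$ and a set $B$ with*
$$\nu_j(B)\ge p^{2^\ell}/\ell,\qquad \mathrm{rad}(B)\le6R/\sqrt\ell .$$

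*Proof.* Take two independent copies $g_j^0,g_j^1$ of each $g_j$. We use the usual box inequality, which follows from $\ell$ applications of Cauchy–Schwarz. It shows that with probability at least $p^{2^\ell}$,
$$d(g_1^{\epsilon_1}\cdots g_\ell^{\epsilon_\ell}a,\,b)\le R\qquad\text{for all }\epsilon\in\{0,1\}^\ell. \tag{3}$$

Put $a_\ell=a$. For $j=\ell,\dots,1$, let $a_{j-1}$ be the midpoint of $g_j^0a_j$ and $g_j^1a_j$. Denote the distance between these two norms by $d_j$, and their distance at the place $v$ by $d_{j,v}$.

Fix an outcome for which (3) holds, and choose $\epsilon$ uniformly at random. At each place the sequence $z_j=g_1^{\epsilon_1}\cdots g_j^{\epsilon_j}a_j$ satisfies the hypothesis of Lemma 12. Hence
$$\sum_jd_j\le\sqrt\ell\sum_v\omega_v\Big(\sum_jd_{j,v}^2\Big)^{1/2}\le6\sqrt\ell\;\mathbb E_\epsilon\, d(z_\ell,b)\le6R\sqrt\ell .$$
Thus (3) implies that some $d_j$ is at most $6R/\sqrt\ell$.

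Consequently there is a fixed $j$ such that $d(g_j^0a_j,g_j^1a_j)\le6R/\sqrt\ell$ with probability at least $p^{2^\ell}/\ell$. The norm $a_j$ depends only on the variables with index greater than $j$. So we can fix all variables except $g_j^0$ without decreasing this probability. Let $B$ be the set of values of $g_j^0$ for which the inequality then holds. ∎

## 6. Halving a measure

**Proposition 14.** *There are $C,c>0$, depending only on $n$ and $\eta$, such that every probability measure $\mu$ on $SL(n,K)$ satisfies*
$$\|\mu\|_{\mathbb P}\le C\theta(\mu)^c .$$

*Proof.* Let $\Lambda(\delta)$ be the supremum of $\|\mu\|_{\mathbb P}$ over the probability measures with $\theta(\mu)\le\delta$. Fix an even integer $\ell$ with $\sqrt\ell>6A(2+1/\eta)$, and put $L=\ell+2$. We claim that for $\delta\le1/4$,
$$\Lambda(\delta)^L\le(1-2^{-L})\,\Lambda(2\delta)^L+C\delta^{2^{-\ell-1}} . \tag{4}$$
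Since $\Lambda\le1$, this recursion implies that $\Lambda(2^{-j})$ decreases exponentially in $j$, which proves the proposition.

Let $\theta(\mu)\le\delta$. Put $k=\lfloor1/(2\sqrt\delta)\rfloor$ and $m=1/(2k)$, so that $\sqrt\delta\le m\le2\sqrt\delta$. We remove from $\mu$, one after another, $k$ measures $m\sigma_1,\dots,m\sigma_k$ of mass $m$. At each step we choose, among all measures of mass $m$ dominated by the current remainder, one whose support has the smallest radius. This is possible because there are only finitely many supports. Write
$$\mu=\tfrac12(\mu_0+\mu_1),\qquad\mu_0=\tfrac1k(\sigma_1+\dots+\sigma_k),$$
and let $r$ be the radius of the support of $\sigma_k$. The construction has three properties.

(i) Each $\sigma_i$ has support of radius at most $r$, and $\theta(\sigma_i)\le\delta/m\le\sqrt\delta$.

(ii) We have $r\ge\eta$, because $\theta(\sigma_k)<1$.

(iii) If $\mathrm{rad}(B)<r$ then $\mu_1(B)<2m$. Otherwise $B$ would have given a better choice at the last step. The same holds for $\check\mu_1$.

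Expand the alternating product $\mu*\check\mu*\dots*\check\mu$ of $L$ factors as the average of $2^L$ products of the measures $\mu_0,\mu_1,\check\mu_0,\check\mu_1$. Since $\theta(\mu_0),\theta(\mu_1)\le2\delta$, each of these products has norm at most $\Lambda(2\delta)^L$. We give a better estimate for one of them, namely
$$\mu_0*\nu*\check\mu_0,\qquad\text{where }\nu=\check\mu_1*\mu_1*\dots*\check\mu_1*\mu_1\text{ has }\ell\text{ factors}.$$

This measure is an average of the measures $\sigma_i*\nu*\check\sigma_j$. Fix $i$ and $j$. By (i) there are adelic norms such that $d(ga,a')\le2r$ on the support of $\check\sigma_j$ and $d(gb',b)\le2r$ on the support of $\sigma_i$. Put $R=A(2r+1)$. By (ii) and the choice of $\ell$ we have $6R/\sqrt\ell<r$. Lemma 13 and (iii) therefore show that
$$p=\nu\{w:d(wa',b')\le R\}\quad\text{satisfies}\quad p^{2^\ell}/\ell\le2m\le4\sqrt\delta .$$
Lemma 11 applies to every other $w$, so
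$$\|\sigma_i*\nu*\check\sigma_j\|_{\mathbb P}\le p+2\sqrt{2^t\sqrt\delta}\le C\delta^{2^{-\ell-1}} .$$
Together with Fact 7(a), this proves (4). ∎

## 7. Irreducible groups

In this section $\mathbb F$ is algebraically closed and $G\le SL(n,\mathbb F)$ is a connected closed subgroup. Let $\mathcal P_D$ be the space of functions on $G$ given by polynomials of degree at most $D$ in the matrix entries, and put $N=\binom{n^2+D}{D}$.

We need a standard quantitative form of escape from subvarieties (compare [EMO] and [BB1]).

**Lemma 15.** *For every probability measure $\mu$ on $G$ and every nonzero $f\in\mathcal P_D$,*
$$\mu^{*N}\{f=0\}\le2\beta(\mu)^{2^{-N}} .$$

*Proof.* Let $Z(U)$ denote the common zero set of a subspace $U\le\mathcal P_D$. Let $p_k$ be the supremum of $\mu^{*k}(Z(U))$ over nonzero subspaces $U$ of codimension at most $k$. Then $p_0=0$, since $\mathcal P_D$ contains the constants.

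Take $U\ne0$ of codimension at most $k+1$ with $Z(U)\neq\emptyset$, and put $U_g=\{x\mapsto f(gx):f\in U\}$. As $Z(U)$ is neither empty nor all of $G$, the stabiliser of $U$ is a proper closed subgroup. Hence for independent $g,g'$ with law $\mu$, we have $U_g=U_{g'}$ with probability at most $\beta(\mu)$. In all other cases $U_g+U_{g'}$ has codimension at most $k$. By Cauchy–Schwarz,
$$\mu^{*(k+1)}(Z(U))^2\le\mathbb E_{g,g'}\,\mu^{*k}\big(Z(U_g+U_{g'})\big)\le\beta(\mu)+p_k .$$
It follows by induction that $p_k\le2\beta(\mu)^{2^{-k}}$. ∎

Our only deep input is the height gap theorem. For a finite set $T$ of matrices over a number field, let $R_v(T)$ be the joint spectral radius at $v$, and put $\hat h(T)=\sum_v\omega_v\log^+R_v(T)$.

**Proposition 16** (Breuillard [Br1]; see also [CHL])**.** *There is $\varepsilon_n>0$ such that $\hat h(T)>\varepsilon_n$ whenever a finite set $T\subseteq GL(n,\overline{\mathbb Q})$ generates a subgroup that is not virtually soluble.*

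**Theorem 17.** *For each $n\ge2$ there are $C,c>0$ with the following property. If $G$ acts irreducibly on $\mathbb F^n$, then every probability measure $\mu$ on $G$ satisfies*
$$\|\mu\|_{\mathbb P^{n-1}(\mathbb F)}\le C\beta(\mu)^c .$$

*Proof.* In characteristic $0$, a virtually soluble subgroup of $GL(n)$ has a soluble normal subgroup whose index and derived length are bounded in terms of $n$ [We, Chapters 3 and 10]. So there is a nontrivial word $W$ in two letters, depending only on $n$, which vanishes on all such subgroups. Choose $D=D(n)\ge n$ so that the entries of $W(x_1^{-1}x_2,x_3^{-1}x_4)$ have degree at most $D$ in each $x_i\in SL(n)$. Put
$$\nu=(\check\mu*\mu)^{*N},\qquad\delta=2\beta(\mu)^{2^{-N}},\qquad\eta=\min(1,\varepsilon_n/4).$$

By Fact 7(a) it suffices to show that $\nu$ has norm at most $C\delta^c$ on each orbit of the group generated by its support. Fix such an orbit and a point $[x]$ in it.

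Call a subset $B$ of the support of $\nu$ *heavy* if $\nu(B)>\delta$. Convolution does not increase $\beta$, so a heavy set lies in no coset of a proper closed subgroup of $G$. By Lemma 15, no nonzero element of $\mathcal P_D$ vanishes on a heavy set. Since $G$ spans $M_n(\mathbb F)$ by Burnside's theorem, both $B$ and $B^{-1}$ span $M_n(\mathbb F)$ when $B$ is heavy.

We shall pass to a field with heights in which no heavy set is degenerate. Then $\theta(\nu)\le\delta$, and Proposition 14 completes the proof.

*Positive characteristic.* Let $K$ be the field generated by the coordinates of $x$ and the entries of the support of $\nu$. If $K$ is finite then $\beta(\nu)=1$, so $\beta(\mu)=1$ and there is nothing to prove. Otherwise $K$ is a field with heights.

Suppose that $\mathrm{rad}(B)=0$, and let $g\in\langle B^{-1}B\rangle$. Then $\inf_ad(ga,a)=0$. All places are non-archimedean, so
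$$\sum_v\omega_v\log^+|\mathrm{tr}\,g|_v\le d(ga,a)$$
for every $a$. Hence $\mathrm{tr}\,g$ lies in the finite field of constants of $K$. The trace is not constant on the connected irreducible group $G$, so $\langle B^{-1}B\rangle$ is not dense in $G$. Thus $B$ is not heavy.

So each of the finitely many heavy sets has positive radius. By taking the scaling factor $M$ of the weights large enough, we make all these radii at least $\eta$.

*Characteristic zero.* Here $G$ contains a non-abelian free group, so $W(x_1^{-1}x_2,x_3^{-1}x_4)$ is not identically $1$ on $G^4$. Considering one variable at a time, we see that it is not identically $1$ on $B^4$ for any heavy $B$.

Normalise $x$ so that one coordinate is $1$. Consider the ring generated by the coordinates of $x$ and the entries of the support of $\nu$. It has a homomorphism to a number field $K$ that keeps any prescribed finite set of nonzero elements nonzero. We choose this homomorphism so that:

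- distinct elements of the support remain distinct;
- for each heavy $B$, the sets $B$ and $B^{-1}$ still span;
- for each heavy $B$, the word above is still not identically $1$ on $B^4$.

Specialisation maps the orbit of $[x]$ equivariantly into $\mathbb P^{n-1}(K)$. By Fact 7(c) we may therefore work over $K$.

Let $B$ be heavy and suppose that $d(ga,a')\le h$ for all $g\in B$. There are $y,y'\in B^{-1}B$ with $W(y,y')\ne1$, so $T=\{1,y^{\pm1},y'^{\pm1}\}$ generates a group that is not virtually soluble. Bounding $R_v(T)$ by operator norms with respect to $a_v$ gives
$$\hat h(T)\le d(ya,a)+d(y'a,a)\le4h .$$
By Proposition 16 we conclude that $\mathrm{rad}(B)\ge\eta$. ∎

*Proof of Theorem 5.* Suppose first that $\dim H=k>0$. The Lie algebra $\mathfrak g$ of $G$ is simple, so the line $\bigwedge^k\mathrm{Lie}(H)$ in $\bigwedge^k\mathfrak g$ is invariant under $H$ but not under $G$. It therefore has a nonzero projection to some nontrivial irreducible summand $V$. This gives an equivariant map $G/H\to\mathbb P(V)$. We have $\dim V\le2^{\dim G}$, and pushing $\mu$ forward to the image of $G$ in $SL(V)$ does not increase $\beta$. So Theorem 17 and Fact 7(c) apply.

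If $H$ is finite, then $\ell^2(G/H)$ embeds equivariantly in $\ell^2(G)$, and we use an orbit map $G\to\mathbb P(\mathfrak g)$. ∎

## 8. Linear groups over arbitrary fields

*Proof of Theorem 3.* We may assume that $\mathbb F$ is algebraically closed. For a closed subgroup $H\le GL(n,\mathbb F)$, let $\overline H$ be the quotient of $H^0$ by its largest soluble normal subgroup, and put $s(H)=\dim\overline H$. We prove the upper bound for measures supported on $H$ by induction on $s(H)\le n^2$. If $s(H)=0$ then $\alpha(\mu)=1$, and there is nothing to prove.

Let $s(H)>0$. The group $\overline H$ is semisimple with trivial centre, and its group of outer automorphisms has order bounded in terms of $n$. So the elements of $H$ that induce inner automorphisms of $\overline H$ form a closed subgroup $H_1$ of bounded index, with a homomorphism $H_1\to\overline H$ extending the quotient map. Compose this with the action on a nontrivial composition factor $V$ of $\mathrm{Lie}(\overline H)$. We obtain a homomorphism $\pi$ from $H_1$ onto a connected irreducible group $G\le SL(V)$, where $2\le\dim V\le n^2$.

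If $Q<G$ is a proper closed subgroup, then $\pi^{-1}(Q)$ is closed and has proper image in $\overline H$. Hence $s(\pi^{-1}(Q))<s(H)$.

Put $\alpha=\alpha(\mu)$. Split $\mu$ along the boundedly many cosets of $H_1$ and translate each part into $H_1$. It suffices to bound the norm of one such part $\mu'$. It has mass at most $1$ and gives mass at most $\alpha$ to every coset of a virtually soluble subgroup.

As long as some coset of a subgroup $\pi^{-1}(Q)$ as above carries remaining mass at least $\sqrt\alpha$, remove that mass from $\mu'$. After normalisation, each removed piece gives mass at most $\sqrt\alpha$ to cosets of virtually soluble subgroups. By the induction hypothesis and Fact 7(b), the sum of the removed pieces has norm at most $C\alpha^{c/2}$.

Let $\mu''$ be what is left, and suppose that it has mass $m>0$. The image of $\mu''/m$ in $G$ has $\beta\le\sqrt\alpha/m$. Apply Theorem 17, where we may assume $c\le1$, and Fact 7(c) for an orbit map $H_1\to\mathbb P(V)$. We get
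$$\|\mu''\|\le m\,C(\sqrt\alpha/m)^c\le C\alpha^{c/2}.$$
This completes the induction. ∎

## 9. Finite groups of Lie type

We use two known results. The first follows from the work of Nori [No] or of Larsen and Pink [LP].

**Proposition 18.** *There is $D=D(n)$ such that, for $p$ large in terms of $n$, every proper subgroup of $SL(n,p)$ lies in the zero set of a polynomial of degree at most $D$ which does not vanish identically on $SL(n,\overline{\mathbb F}_p)$.*

The second is the outcome of the Bourgain–Gamburd argument [BG], with the product theorem of [PS] and [BGT] as input. See [BGGT] for an account.

**Proposition 19.** *For all $n$ and $\kappa>0$ there is $\kappa'>0$ with the following property for all large $p$. Let $\nu$ be a symmetric probability measure on $SL(n,p)$ giving mass at most $p^{-\kappa}$ to every coset of every proper subgroup. Then $\nu$ has norm at most $p^{-\kappa'}$ on the functions of mean zero.*

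*Proof of Theorem 6.* Let $\gamma=C\beta(\mu)^c$ be the bound of Theorem 5 for $SL(n,\mathbb C)$. We may assume that $\gamma\le1/2$. It suffices to treat the primes in $(x/2,x]$ for large $x$.

Put $\ell=\lceil\log x/\log(1/\gamma)\rceil$. The mass $\mu^{*\ell}(gH)$ is a matrix entry of $T_\mu^\ell$ on $\ell^2(G/H)$, so $\beta(\mu^{*\ell})\le\gamma^\ell\le1/x$. Take $D$ from Proposition 18, and let $\nu=\mu^{*\ell N}$ and $\kappa=2^{-N}$. By Lemma 15, the zero set of any nonzero element of $\mathcal P_D$ has $\nu$-mass at most $2x^{-\kappa}$.

Let $f_1,\dots,f_q$ be the monomials of degree at most $D$ that are not divisible by $x_{11}x_{22}\cdots x_{nn}$. They form a basis of $\mathcal P_D$ for $SL(n)$ in every characteristic. Choose $g_1,\dots,g_q$ independently with law $\nu$, and put $\Delta=\det(f_i(g_j))\in\mathbb Z$. Exposing the $g_j$ one at a time shows that $\Delta=0$ with probability at most $2qx^{-\kappa}$.

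We have $|\Delta|\le x^{O_\mu(1)}$, so a nonzero $\Delta$ has $O_\mu(1)$ prime factors in $(x/2,x]$. By Markov's inequality, all but $O_\mu(\sqrt x)$ of these primes satisfy
$$\Pr(p\mid\Delta)\le2qx^{-\kappa}+x^{-1/2}\le p^{-\kappa/2}.$$

If all $g_j$ lie modulo $p$ in one coset of a proper subgroup, then $p\mid\Delta$ by Proposition 18. So for the primes just described, every such coset has $\nu$-mass at most $p^{-\kappa/2q}$. Proposition 19 shows that each eigenvalue $\lambda$ of $\mu$ on the functions of mean zero satisfies $|\lambda|^{\ell N}\le p^{-\kappa'}$, with $\kappa'=\kappa'(n)$. For large $x$ we have $\ell\le2\log x/\log(1/\gamma)$ and $p\ge\sqrt x$. Hence $|\lambda|\le\gamma^{\kappa'/4N}$. ∎

## 10. Examples

**Example 20.** Let $\mu$ be uniform on a free basis of a free subgroup of rank $k\ge3$ in $SL(2,\mathbb Z)$. Then $\alpha(\mu)=2/k$, and $\|\mu\|=2\sqrt{k-1}/k$ by [AO]. So the exponent in Theorem 3 cannot exceed $1/2$.

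**Example 21.** Approximate subgroups of complex linear groups are controlled by nilpotent groups [BGT], but nilpotent groups do not suffice in Theorem 3. Let $\mu$ be uniform on the affine maps $y\mapsto iy+i^2$, $1\le i\le k$. The affine group is soluble, so $\|\mu\|=1$.

A virtually nilpotent group of affine maps with positive rational slopes consists of translations or fixes a point. Our maps have distinct slopes, and no three of them agree at a point. So a coset of a virtually nilpotent subgroup contains at most two of them.

**Example 22.** Theorem 5 gives sum-product estimates with no relation between the sizes of the sets. There is an absolute constant $c>0$ such that, for all finite nonempty $X\subseteq\mathbb C^*$ and $B\subseteq\mathbb C$,
$$|X+B|\cdot|X^{-1}+B|\ge c\,|B|^c\,|X|^2 .$$

Indeed, let $\mu$ be uniform on the Möbius maps $y\mapsto b'+1/(y-b)$ with $b,b'\in B$. At most $|B|$ of these maps send a given point to a given point. A proper closed subgroup of $PGL(2,\mathbb C)$ has an orbit of size at most $2$ on the projective line or has order at most $60$. Hence $\beta(\mu)\le60/|B|$.

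Each of the maps sends at least $|X|$ points of $X+B$ into $X^{-1}+B$. Therefore
$$|X|\le\|\mu\|_{\mathbb P^1}\,|X+B|^{1/2}\,|X^{-1}+B|^{1/2},$$
and the estimate follows from Theorem 5.
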